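\documentclass{article}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{rema}[lem]{Remark}
\newenvironment{proof}{\paragraph*{Proof}}{\hfill$\Box$\par\medskip}

\newcommand\PGL{{\mathrm{PGL}}}
\newcommand\Ad{{\mathrm{Ad}}}
\newcommand\vol{\widehat{\mathrm{vol}}}
\newcommand\eps\varepsilon
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PPP{{\mathbb P}}
\newcommand\p{{\mathfrak p}}
\newcommand\Xns{X_{\mathrm{ns}}^+}
\newcommand\Xs{X_{\mathrm{s}}^+}
\newcommand\tQ{\widetilde Q}
\newcommand\ov\overline
\newcommand\Nm{{\mathrm N}}

\title{Heights of rational points on non-split Cartan curves\\ for the triangle group $(2,3,11)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
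We bound, by a power of the level, the height of all rational points on the curves attached to normalizers of Cartan subgroups of large prime level over the Shimura curve of signature $(2,3,11)$. We deduce that a non-CM rational point of that Shimura curve has Galois image in the normalizer of a Cartan subgroup for an absolutely bounded number of primes only.

AMS 2020 Mathematics Subject Classification 11G18 (primary), 11G50, 14G05, 14G40 (secondary).
\end{abstract}

\tableofcontents

\section{Introduction}

Semistable and regular models of the modular curves $\Xns(p)$ were described by Edixhoven and Parent in \cite{EP21} and \cite{EP22}, with a view to their rational points. After the work of Serre, Mazur, and Bilu and Parent \cite{BP}, those points are what remains of Serre's uniformity question over $\Q$. The difficulty is that every quotient of the Jacobian should have rank at least its dimension, which defeats the methods of Mazur, Chabauty and Manin--Demjanenko. Quadratic Chabauty has settled a few levels (see \cite{BDMTV}, \cite{HLLMP}). It always gives a finite set of $\ell$-adic points (Dogra and Le Fourn \cite{DLF}), but it does not bound heights. Height bounds are known for integral points \cite{BS}. The closest precedent for what follows is Parent's polynomial bound for quadratic points on $X_0(p)$ in \cite{Par}, which is conditional on Brumer's conjecture and uses a large quotient of rank zero. (A proof of Vojta's conjectures, and of uniformity, has just been announced by Alp\"oge, with the proofs omitted; see \cite{Tur}, Section~1.4. We make no use of it.)

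The same problem arises over any Shimura curve of genus $0$ with an elliptic point of order $2$. Here we treat the curve $X(1)\simeq\PPP^1$ uniformized by the arithmetic triangle group $(2,3,11)$, which is defined over $F=\Q(\cos\frac{2\pi}{11})$. Its covers $\Xns(\p)$ present the same rank obstruction. Their elliptic points allow the abelian varieties they parametrize to have arbitrarily many bad primes, so the approach through modularity of \cite{Alp} does not apply either. We prove that there is an absolute constant $c$ such that, for all primes $\p$ of large norm,
$$
h(j(P))\le (\Nm\p)^c\qquad\text{for every }P\in \Xns(\p)(F).
$$
This holds even over $\Q(\zeta_{11})$, and for $\Xs(\p)$ too (Theorem~\ref{main}). It is an unconditional effective Mordell theorem for those curves. It implies a weak form of Serre's uniformity: the number of primes at which a non-CM point of $X(1)(F)$ has image in the normalizer of a Cartan subgroup is absolutely bounded (Corollary~\ref{uniform}).

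Vojta's proof of Mordell's conjecture \cite{V91} compares two points of large height which have the same direction in the Mordell--Weil group. As Bombieri showed for the Thue--Siegel method \cite{Bom}, an argument of this kind becomes effective once one of the two points is known. For the known point we take the Heegner point $Q$ coming from the elliptic point of order $e=11$. Kolyvagin's method forces any rational point, suitably moved by the Hecke algebra, to have nearly the direction of $Q$. But the height of $Q$ has the same order of magnitude as the error terms, so everything depends on constants. We show that Vojta's argument works as soon as the height of $Q$ is more than $9$ times the average height of small points (Sections~\ref{product} and~\ref{points}), and that the actual ratio is at least $e$, up to a small error (Section~\ref{anchor}).

For $\mathrm{PSL}_2(\Z)$ the largest elliptic order is $3$. The method therefore misses the classical curves by a factor $3$, and {\em we prove nothing about $\Xns(p)(\Q)$ itself}.

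\medskip

{\bf Notation.} We put $K=\Q(\zeta_{11})$, and $\p$ is a prime of $F$ whose norm $q$ is assumed large. The letter $c$ denotes a positive absolute constant which may change from line to line. Implied constants are absolute, $o(1)$ refers to $q\to\infty$, and $A\preccurlyeq B$ means $A\ll_\eps q^\eps B$ for all $\eps>0$. Heights, arithmetic degrees and volumes are divided by the degree of a field of definition $k$, and sums over places carry the weights $[k_v:\Q_v]/[k:\Q]$. We use adelic line bundles as in \cite{Z95}, additively and with rational or real coefficients. A real number stands for the trivial bundle with that constant height.

\section{Structure of the curve $X(\p)$}
\label{structure}

\subsection{Quotients and Jacobians}

Let $B$ be the quaternion algebra over $F$ ramified exactly at the four non-identical real places. The norm one units of a maximal order, modulo $\pm1$, form the triangle group $\Delta$ of signature $(2,3,11)$ (\cite{Shi}, \cite{Tak}). Let $X(1)\simeq\PPP^1_F$ be the Shimura curve of maximal level for $B^\times/F^\times$, and $M=X(\p)$ its cover of principal level $\p$, with group $G=\PGL_2(\F_q)$. The curve $M$ has two geometric components and no elliptic point. Its quotients $\Xns(\p)$ and $\Xs(\p)$ by the normalizers of the non-split and split Cartan subgroups are geometrically connected.

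The field $F$ has narrow class number one, $K$ has class number one, and $O_K^\times/O_F^\times$ has order $11$. The elliptic point of order $11$ has CM by $O_K$. Fix a point $\tQ$ of $M$ above it. This makes $C=(O_K/\p)^\times/\F_q^\times$ a Cartan subgroup of $G$, which contains the stabilizer $\mu\simeq\Z/11\Z$ of $\tQ$. By Shimura's reciprocity law, $\tQ$ is defined over the ring class field of $K$ of conductor $\p$, whose Galois group $C/\mu$ acts through the action of $C$. Let $N$ be the normalizer of $C$. We set
$$
Y=M/N,\qquad Q=\text{the image of }\tQ\text{ in }Y(K).
$$

By Jacquet--Langlands, $H^0(M,\Omega^1)=\bigoplus_f\sigma_f$ over $\mathbb C$. Here $f$ runs through the Hilbert newforms of parallel weight $2$, trivial character and level $\p$ or $\p^2$, and $\sigma_f$ is an irreducible representation of $G$ of dimension $q-1$, $q$ or $q+1$. Let $n$ be the number of these forms. By Riemann--Hurwitz, $n\asymp q^2$, and both $\Xns(\p)$ and $\Xs(\p)$ have genus $(\frac12+o(1))n$.

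Call $f$ {\em regular} if it has no CM and $\dim\sigma_f\ne q$. Each representation of $G$ occurs for $O(q)$ forms (Chevalley--Weil), and for a CM form $\sigma_f$ is isomorphic to its quadratic twist. Hence all but $O(q)$ forms are regular. For regular $f$, the invariants of $\sigma_f$ under the two normalizers have the same dimension, $0$ or $1$ (see \cite{dSE}).

\subsection{Reduction}
\label{reduction}

Outside $\p$ our curves have smooth models, obtained as quotients of those of Carayol \cite{Car}. We choose a coordinate $j$ on the model $\PPP^1_{O_F}$ of $X(1)$, with $j(Q)=0$.

Above $\p$, and with an auxiliary rigidifying level, each geometric component of $M$ reduces in Carayol's model to $q+1$ Igusa curves, which cross at the supersingular points. The local rings there are those of the first Lubin--Tate cover. Let $\pi$ be a uniformizer at $\p$. After adjoining $\varpi=\pi^{1/(q^2-1)}$, one blow-up at each such point gives a semistable model (\cite{Yos}; for modular curves see Section~2 of \cite{EP21} and of \cite{EP22}). The new components are Drinfeld curves $\alpha^q\beta-\alpha\beta^q=1$, where $\varpi\alpha$ and $\varpi\beta$ are the coordinates of a basis of the $\pi$-torsion of the formal module. Each meets each Igusa curve once, at a node $xy=\varpi$. The deformation parameter has generic absolute value $|\pi|^{q/(q+1)}$ along it. Removing the auxiliary level divides locally by tame groups of bounded order, acting on the deformation parameter through a group of order at most $11$.

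Let $\Sigma$ be the resulting skeleton of a geometric component of $M$. Its complement is a disjoint union of open discs. We shall use three facts.
\begin{itemize}
\item[(R1)] $\Sigma$ has diameter $O(q^{-2}\log q)$, and contains the preimage of the Gauss point of $\PPP^1$.
\item[(R2)] On $\Sigma$ one has $|j|\ge q^{-11}$. The part where $|j|<1$ is empty, or consists of one Drinfeld vertex and its $q+1$ edges.
\item[(R3)] The points $s\tQ$, for $s\in N/\mu$, lie in distinct discs of the complement.
\end{itemize}
The first two are read off from the description. For (R3), the reduction of the elliptic point has no extra automorphism, as $q$ is large. If $\p$ is inert in $K$, the formal module is a Lubin--Tate module for $K_\p$, and the coordinates of its torsion points, divided by $\varpi$, have distinct reductions. If $\p$ splits, the point is ordinary. Then $s\tQ$ and $\tQ$ have the same reduction only for $s\in\mu U$ with $U$ unipotent, and $N\cap\mu U=\mu$.

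\subsection{Green functions}

Let $Z$ be a geometric component of $M$, or one of $\Xns(\p)$, $\Xs(\p)$, and let $d$ be the degree of $j$ on $Z$. Put $h(x)=h(j(x))$. Let $\ov\xi$ be $\frac1dj^*\mathcal O(1)$ with the metrics defining the Weil height. It is nef of degree $1$, with $\ov\xi{}^2=0$, and $\xi$ is the Hodge class. We identify a point $x$ with $x-\xi$ in the Jacobian, write $\langle x,y\rangle$ and $|x|$ for the N\'eron--Tate pairing and norm, and $x_f$ for the $f$-component of $x$.

Let $g_v(x,y)$ be the Green function at $v$ for the curvature of $\ov\xi$, normalized to have mean zero. N\'eron's formula reads
\begin{equation}
\label{neron}
\sum_v g_v(x,y)=\frac{h(x)+h(y)}d-\langle x,y\rangle .
\end{equation}
For $x=y$, the right side is the degree of the tangent line, metrized by the $g_v$. Set $g_v=0$ and $\langle x,y\rangle=0$ between different components of $M$. The Green function of a quotient of $M$ is then the sum of that of $M$ over the group. For $\PPP^1$ it is $\log^+|j|+\log^+|j'|-\log|j-j'|$.

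By a {\em system of discs} at $x$ we mean, for each $v$, an analytic open disc around $x$ with a coordinate $z_v$ onto the unit disc vanishing at $x$, almost all of them being residue discs of a smooth model. Its {\em height} $\kappa(x)$ is the degree of the cotangent line at $x$ for the norms $\|dz_v\|=1$.

\begin{lem}
\label{green}
{\rm (a)} Every $x\in Z(\ov\Q)$ has a system of discs with $\kappa(x)\le|x|^2+O(1)$. Its non-archimedean discs map into residue classes of $\PPP^1$, and its archimedean discs have hyperbolic diameter less than any prescribed absolute constant.

{\rm (b)} One has $|Q|^2\ge 11\,|\tQ|^2-O(1)$, the norms being taken on $Y$ and on $M$.
\end{lem}

\begin{proof}
By (\ref{neron}), for (a) it is enough to bound $\sum_v\lim_{y\to x}(g_v(x,y)+\log|z_v(y)|)$ from above. As $|Q|^2=\sum_{s\in N}\langle\tQ,s\tQ\rangle$ and $h(Q)=0$, for (b) it is enough to bound $\sum_v\sum_{s\in N\setminus\mu}g_v(\tQ,s\tQ)$ from above.

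At a finite place $v\nmid\p$, $g_v$ is the intersection multiplicity on the smooth model. We take the residue disc, which contributes $0$ to (a). For (b), enlarge the sum to $s\in G\setminus\mu$. As $M$ is \'etale over the stack $X(1)$ at $v$, the result depends only on that stack near the elliptic point. It is therefore independent of $\p$, and zero for almost all $v$.

At $v|\p$, let $r$ be the retraction to $\Sigma$. On $M$, $g_v(x,y)$ is $g_v(r(x),r(y))$, plus $-\log|z(x)-z(y)|$ if the two points lie in the same disc of the complement, with coordinate $z$. The first term is $O(q^{-2}\log q)$ by (R1). The normalizers have order $O(q)$, so by (R3) the contribution to (b) is $o(1)$. For (a), take the image in $Z$ of the disc containing a lift of $x$. It is a disc whose coordinate is the norm of that of the disc above, and its contribution is again $o(1)$.

At an archimedean place, $Z$ is the quotient of the upper half plane by a congruence subgroup $\Delta_Z$ of $\Delta$. The curvature of $\ov\xi$ and the hyperbolic probability measure are pulled back from $\PPP^1$, and their difference has a bounded potential. So, with $K_t$ the heat kernel of the orbifold $Z$,
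$$
g_v(x,y)=2\pi\int_0^\infty\Big(K_t(x,y)-\frac1{\mathrm{area}(Z)}\Big)dt+O(1).
$$
Now $K_1$ is bounded by the heat kernel of $X(1)$, and the first eigenvalue of $Z$ is at least $3/16$ (\cite{GJ} and Jacquet--Langlands). Hence the range $t\ge1$ contributes $O(1)$. For $t\le1$, expand $K_t$ as a sum over $\Delta_Z$ and bound the distant terms by the same sum over $\Delta$. For any fixed small $r_0$ we get
$$
g_v(x,y)=\sum_{\gamma\in\Delta_Z}\log^+\frac{r_0}{\mathrm{dist}(x,\gamma y)}+O(1).
$$
In a standard chart $z$ of the orbifold, of fixed size, this is $-\log|z(x)-z(y)|+O(1)$. That gives (a). Applied on $Y$ and on $M$, the formula also shows that $g_v(Q,\cdot)-\sum_{s\in\mu}g_v(s\tQ,\cdot)$ is bounded near $\tQ$, which gives (b).
\end{proof}

The function $|x_f|^2$ is the height for a nef adelic line bundle $\ov L_f$ on $Z$, pulled back from the Jacobian. Let $e_f$ be its degree and $\nu_{f,v}$ its curvature. The number
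$$
a_f(Z)=\ov\xi\cdot\ov L_f
$$
should be thought of as the average of $|x_f|^2$ over the points where $j$ is a root of unity. It is the same for both components of $M$, and we then write $a_f(M)$.

\begin{lem}
\label{quasi}
There is a vector $\Pi_f$ with $|\Pi_f|^2\le2e_fa_f(Z)$, which is zero if $Z$ is a component of $M$, such that
\begin{equation}
\label{potential}
|x_f|^2=e_f\frac{h(x)}d+\langle\Pi_f,x\rangle+a_f(Z)-\sum_v\int g_v(x,y)\,d\nu_{f,v}(y).
\end{equation}
The last sum is $O(q^c)$. For the quotient of $M$ by a normalizer $N'$ one has
\begin{equation}
\label{descent}
a_f(M/N')=\#N'\;\frac{\dim\sigma_f^{N'}}{\dim\sigma_f}\;a_f(M).
\end{equation}
\end{lem}

\begin{proof}
After changing its metrics by the potentials in (\ref{potential}), the bundle $\ov L_f-e_f\ov\xi$ is flat. Its height is then a linear form plus a constant, and intersecting with $\ov\xi$ identifies the constant. The energy of a potential is non-negative, so $0\le\ov L{}_f^2\le2e_fa_f(Z)-|\Pi_f|^2$. On $M$ the class $L_f$ is $G$-invariant and $M/G$ has genus $0$, whence $\Pi_f=0$.

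The measures $\nu_{f,v}$ are positive, and their sum is the canonical measure of \cite{Z93} multiplied by twice the genus. So the integrals vanish at finite $v\nmid\p$. On $M$, the canonical measure is carried by $\Sigma$ at $v|\p$. At infinity, $\sum_f\nu_{f,v}$ is the Bergman measure, which is $\ll$ the hyperbolic area because the injectivity radius of $M$ is $\gg1$. The bound $O(q^c)$ now follows from the descriptions of $g_v$ in the previous proof.

Finally, the pull-back of $|x_f|^2$ from $M/N'$ is $\#N'$ times the squared norm of the projection of $x_f$ to the $N'$-invariants. Averaging over $G$, which fixes $\ov\xi$, gives (\ref{descent}) by Schur's lemma.
\end{proof}

\section{The height of the elliptic point}
\label{anchor}

\begin{theo}
\label{heegner}
There are a number $b\asymp q^{-2}\log q$ and a set $\mathcal F$ of regular forms $f$ with $Q_f\ne0$ such that
\begin{itemize}
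\item[\rm(i)] $|Q|^2\ge(11-o(1))\,nb$;
\item[\rm(ii)] $\sum_{f\notin\mathcal F}|Q_f|^2=o(1)$;
\item[\rm(iii)] $a_f(Y)\le(2.2+o(1))\,b$ for $f\in\mathcal F$.
\end{itemize}
Moreover $|Q|^2$ and all the $a_f(Z)$ are $O(q^c)$.
\end{theo}

\begin{proof}
Let $\lambda_f$ denote the unitarily normalized Hecke eigenvalues, and $\eta$ the quadratic character of $K/F$. The letter $\psi$ denotes a character of $C/\mu$, seen also as a ring class character. We write $\tQ_{f,\psi}$ for the corresponding component of $\tQ_f$, and $L(s,f,\psi)$ for the Rankin--Selberg $L$-function, with centre $\frac12$. Its conductor is $O(q^4)$. A superscript $\p$ removes the Euler factor at $\p$, so that
$$
L^\p(s,f,\psi)=L^\p(2s,\eta)\sum_{\mathfrak a\subset O_K,\ (\mathfrak a,\p)=1}\frac{\lambda_f(\Nm_{K/F}\mathfrak a)\,\psi(\mathfrak a)}{(\Nm\mathfrak a)^s}.
$$
We use the Ramanujan bound \cite{Bla}, and $L(1,\Ad f)^{\pm1}\preccurlyeq1$ (see \cite{BH}). By {\em almost all} $f$ we mean all but $O(q^{2-\delta})$, for some absolute $\delta>0$.

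\medskip

{\bf Step 1: the Gross--Zagier formula.} By Theorem~1.2 of \cite{YZZ}, the height of the $\psi$-part of $\tQ$, measured along a unit vector $\varphi$ of $\sigma_f$, is
\begin{equation}
\label{GZ}
\gamma\;\frac{(L^\p)'(\frac12,f,\psi)}{L^\p(1,\Ad f)}\int_{K_\p^\times/F_\p^\times}(t\varphi,\varphi)\,\psi(t)\,dt .
\end{equation}
The measure gives volume $1$ to the units. The factor $\gamma$ is $\asymp\mathrm{area}(M)^{-1}\asymp q^{-3}$. It is independent of $f$ and $\psi$, because at all other finite places both are unramified and the vector is spherical (see \cite{CST} for these local factors).

The integral is $O(1)$. Indeed either the torus is compact, or it is split and temperedness bounds the integrand by $\min(1,O(kq^{1-k/2}))$ on elements of valuation $\pm k\ne0$.

Let $f$ be regular. Then $\sigma_f$ is attached to a pair of characters $\theta^{\pm1}$ of a Cartan subgroup. Call $\psi$ {\em exceptional} for $f$ if that subgroup is $C$ and $\psi=\theta^{\pm1}$. Any other $\psi$ occurs exactly once in $\sigma_f$, and for the matching eigenvector the integral equals $1$. (In the split case, the coefficients at non-units factor through the unipotent invariants of $\sigma_f$, where $\psi$ does not occur.) For such $\psi$ the conductor at $\p$ is $\p^4$, the Euler factor at $\p$ is $1$, and the sign is $-1$ by the theorem of Tunnell and Saito. Hence, for non-exceptional $\psi$,
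\begin{equation}
\label{exact}
|\tQ_{f,\psi}|^2=\frac{\gamma\,A(f,\psi)}{L^\p(1,\Ad f)},\qquad
A(f,\psi):=\frac1{\pi i}\int_{(2)}L^\p(\tfrac12+s,f,\psi)\,w(s)\,q^{2s}\frac{ds}{s^2}.
\end{equation}
Here $w$ is a fixed function built from the gamma factors. It is holomorphic for $\mathrm{Re}\,s>-1$, decays exponentially on vertical lines, and $w(0)=1$. We use the same definition of $A(f,\psi)$ for all $\psi$.

\medskip

{\bf Step 2: second moments.} We have the large sieve inequality
\begin{equation}
\label{sieve}
\sum_f\Big|\sum_{W/2<\Nm\mathfrak m\le W}x_{\mathfrak m}\lambda_f(\mathfrak m)\Big|^2\preccurlyeq(q^2+W)\sum|x_{\mathfrak m}|^2.
\end{equation}
Let us recall the usual proof of its dual form. Integrate $|\sum_fy_ff|^2$ over the region of the product of five half planes where the real part lies in a fundamental domain for $O_F$ and all imaginary parts lie in $[W^{-1/5},2W^{-1/5}]$. By Parseval the result is $\gg\sum_{\mathfrak m}|\sum_fy_f\lambda_f(\mathfrak m)|^2$. A matrix of $\Gamma_0(\p^2)$ which carries a given point of the region into the region has its lower left entry $O(W^{1/5})$ at all real places, and that entry determines it up to $O(1)$ choices. So the region covers the Hilbert modular variety $O(1+W/q^2)$ times. As the $f$ are orthogonal, with squared Petersson norms $\preccurlyeq q^2$, we get (\ref{sieve}).

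By the approximate functional equation, both $A(f,\psi)$ and $L'(\frac12,f,\psi)$ (when the sign is $-1$) are controlled by Dirichlet polynomials of length $q^{2+\eps}$ on the line $\mathrm{Re}\,s=\frac12+\eps$. So (\ref{sieve}) and (\ref{GZ}) give, for each $\psi$,
\begin{equation}
\label{moments}
\sum_f|A(f,\psi)|^2\preccurlyeq q^2,\qquad\sum_f|\tQ_{f,\psi}|^4\preccurlyeq q^{-4}.
\end{equation}
As $|Q_f|^2\le\#N\,|\tQ_{f,1}|^2$, we obtain $\sum_f|Q_f|^4\preccurlyeq q^{-2}$. By Cauchy--Schwarz, {\em any set of $O(q^{2-\delta})$ forms contributes $o(1)$ to $|Q|^2$.}

\medskip

{\bf Step 3: $|\tQ_f|^2$ is almost constant.} By (\ref{moments}), almost all $f$ satisfy $|A(f,\psi)|\le q^{3/4}$ and $|\tQ_{f,\psi}|^2\le q^{-9/4}$ for every $\psi$. There are at most two exceptional characters, so for such regular $f$ we may sum (\ref{exact}) over all $\psi$ with an error $\preccurlyeq q^{-9/4}$.

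Averaging $A(f,\psi)$ over $\psi$ selects the ideals $\mathfrak a=(x+y\zeta_{11})$ with $x\in O_F$ and $y\in\p$. Those which are not generated by an element of $O_F$ have norm $\gg q^2$. Balancing the generator by a unit of $F$, one sees that $O(q^{1+\eps})$ of them have norm at most $q^{2+\eps}$. By (\ref{sieve}), their contribution has mean square $\preccurlyeq q^{-1}$ over $f$, so it is at most $q^{-1/4}$ for almost all $f$. The remaining ideals contribute
\begin{equation}
\label{diagonal}
\frac1{\pi i}\int_{(2)}\frac{L^\p(1+2s,\eta)\,L^\p(1+2s,\Ad f)}{\zeta_F^\p(2+4s)}\,w(s)\,q^{2s}\frac{ds}{s^2}.
\end{equation}

For regular $f$, the lift $\Ad f$ is cuspidal on $\mathrm{GL}_3$ \cite{GJ}, and it determines $f$ up to $O(1)$ quadratic twists. By \cite{TZ}, the cuspidal $L$-functions of $\mathrm{GL}_3$ over $F$ with analytic conductor at most $W$ have altogether $\ll(WT)^{c\delta}$ zeros with $\mathrm{Re}\,s\ge1-\delta$ and $|\mathrm{Im}\,s|\le T$. So for a small fixed $\delta$ and $T=\log^2q$, almost all $L(s,\Ad f)$ have no zero in that box. As usual, this implies $\frac{L'}L(1,\Ad f)\ll\log\log q$, and $L(s,\Ad f)\preccurlyeq1$ in the box of half the size. Shifting the contour, (\ref{diagonal}) becomes
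$$
\frac{4L(1,\eta)}{\zeta_F(2)}\,L^\p(1,\Ad f)\,(1+o(1))\log q .
$$
There are $\asymp q$ characters $\psi$. Hence there is $b\asymp q^{-2}\log q$, independent of $f$, with
\begin{equation}
\label{flat}
|\tQ_f|^2=(1+o(1))\,b\qquad\text{for almost all }f.
\end{equation}
In particular $|\tQ|^2\ge(1-o(1))nb$, and (i) follows from Lemma~\ref{green}(b).

\medskip

{\bf Step 4: the averages $a_f$.} Let $m_{f,v}$ be the probability measure on $\PPP^1$ proportional to $j_*\nu_{f,v}$. On $M$ the measures $\nu_{f,v}$ are $G$-invariant, so (\ref{potential}) at $x=\tQ$ reads
$$
a_f(M)=|\tQ_f|^2+\frac{e_f}d\sum_vu_{f,v},\qquad u_{f,v}=\int\log^+\frac1{|j|_v}\,dm_{f,v},\qquad\frac{e_f}d\asymp q^{-2}.
$$
Only the places above $\p$ and $\infty$ contribute.

At infinity, $\sum_fm_{f,v}$ is $\ll q^2$ times the hyperbolic measure, for which $|j|^{-1/11}$ is integrable. Jensen's inequality gives $\sum_f\exp(u_{f,v}/11)\ll q^2$. Above $\p$, the measure $\sum_f\nu_{f,v}$ gives a vertex twice its genus, and an edge at most $2$. By (R2), $\sum_fu_{f,v}\ll q\log q$. Both bounds persist, by convexity, for the weighted sums over the places in question. Therefore, for any fixed $\eps>0$, almost all $f$ have $\sum_vu_{f,v}\le\eps\log q$.

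With $\eps$ small and (\ref{flat}), we get $a_f(M)\le1.1\,b$ for almost all $f$. Let $\mathcal F$ be the set of regular forms with this property and with $Q_f\ne0$. Then (ii) follows from Step~2, and (iii) from (\ref{descent}). The last assertion follows from (\ref{moments}) and Lemma~\ref{quasi}.
\end{proof}

\section{An inequality on a product of two curves}
\label{product}

In this section $X$ and $Y$ are arbitrary curves of positive genus over a number field, each with a finite map to $\PPP^1$. Let $\ov\xi_1$ and $\ov\xi_2$ be the pull-backs to $X\times Y$ of the bundles $\ov\xi$, defined as in Section~\ref{structure}. Fix algebraic points $P\in X$ and $Q\in Y$, with systems of discs.

Let $T\in\mathrm{Hom}(\mathrm{Jac}\,X,\mathrm{Jac}\,Y)\otimes\R$, and let $\tau$ be the trace of $T^*T$ on $H^0(X,\Omega^1)$. Let $\ov{\mathcal P}$ be the pull-back of the Poincar\'e bundle whose height is $\langle Tx,y\rangle$, so that $\mathcal P^2=-2\tau$. Let $\ov P$ be the flat bundle whose height is $\langle x,P\rangle$. Given $a_1,a_2>0$ and $\lambda\in\R$, we put
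$$
\ov V=a_1\ov\xi_1+a_2\ov\xi_2-\ov{\mathcal P}-\lambda\ov P .
$$
This is Vojta's divisor with one more term, the last one. For each $v$, choose a trivialization of $V$ on the product of the two discs, with norm $1$ at $(P,Q)$ and norm at least $e^{-\epsilon_v}$ everywhere. Set $\epsilon=\sum_v\epsilon_v$.

\begin{theo}
\label{vojta}
Assume $0<t_1<a_1$, $0<t_2<a_2$ and $2a_1a_2>2\tau+t_1t_2+2g_Ya_1^2$, where $g_Y$ is the genus of $Y$. Then
$$
\ov V{}^3\le t_1t_2\,\big(3h_{\ov V}(P,Q)+3\epsilon+t_1\kappa(P)+t_2\kappa(Q)\big).
$$
\end{theo}

\begin{proof}
By continuity we may assume that all coefficients are rational.

\medskip

{\bf Step 1: Dyson's lemma} (compare \cite{V89}). Define the index of a power series at $(P,Q)$ by giving $x^iy^k$ the weight $i/t_1+k/t_2$. On the corresponding weighted blow-up, normalize the exceptional $\Q$-divisor $E$ so that sections of $m(V-E)$ are the sections of $mV$ of index at least $m$. Then $E^2=-t_1t_2$. We claim that $\widetilde V=V-E$ is nef.

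It is positive on $E$ and, as $t_i<a_i$, on the strict transforms of the fibres. Let $D$ be another irreducible curve, with equation $s$ of index $\iota$, and put $d_2=D\cdot\xi_2>0$. Restricting $s$ to $X\times\{Q\}$ gives $t_1\iota\le d_2$. The derivative $\partial s/\partial y$ defines a non-zero section on $D$ of a line bundle of degree $D^2+(2g_Y-2)d_2$. It has index at least $\iota-1/t_2$. Its local intersection number with $D$ therefore gives
$$
t_1t_2\,\iota(\iota-1/t_2)\le D^2+(2g_Y-2)d_2 .
$$
So $\widetilde D=D-\iota E$ satisfies $\widetilde D^2\ge-2g_Yd_2^2$. The classes $\widetilde D+g_Yd_2\xi_2$ and $\widetilde V-g_Ya_1\xi_2$ then have non-negative squares, and positive products with $\xi_2$. By the Hodge index theorem their product is non-negative. That product is $\widetilde V\cdot\widetilde D$, which proves the claim. As $\widetilde V^2>0$, the class $V$ is big.

\medskip

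{\bf Step 2: a lower bound for the volume.} Let $\ov\theta_1$ and $\ov\theta_2$ be the nef bundles with heights $|x|^2$ and $|y|^2$. We add to $\ov V$ a small positive multiple of $\ov\theta_2$, which will tend to $0$ at the end; the errors it causes are written $o(1)$. There are then $t_0$ and $A_0$ such that $\ov V+t_0\ov\theta_1+A_0$ is nef. We claim that for all large $A$
\begin{equation}
\label{volume}
\vol(\ov V+A)\ge(\ov V+A)^3=\ov V{}^3+3AV^2 .
\end{equation}
This needs a proof because the metrics of $\ov V$ need not be semipositive.

Put $\ov V_t=\ov V+t\ov\theta_1+A$ for $0\le t\le t_0$. These bundles are big for $A$ large. By arithmetic Fujita approximation (\cite{Chen}, \cite{Y09}), on some birational model $\ov V_t=\ov H+\ov D$, with $\ov H$ nef, $\ov D$ effective, and $\ov H{}^3$ as close to $\vol(\ov V_t)$ as we wish. The bundle $\ov\theta_1$ comes from the curve $X$, so $\ov D\cdot\ov\theta{}_1^2=c_X\,D\cdot\theta_1$ for a constant $c_X\ge0$. Hence, for $A\ge A_0+t_0c_X$,
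$$
\ov D\cdot\ov V_t\cdot\ov\theta_1\ge\big(A-A_0-(t_0-t)c_X\big)\,D\cdot\theta_1\ge0 .
$$
Also $\ov D\cdot\ov H\cdot\ov\theta_1\ge0$, and so $\ov H{}^2\cdot\ov\theta_1\le\ov V{}_t^2\cdot\ov\theta_1$. Yuan's inequality \cite{Y08} says that $\vol(\ov H-u\ov\theta_1)\ge\ov H{}^3-3u\,\ov H{}^2\cdot\ov\theta_1$ for $u>0$. It follows that
$$
\vol(\ov V_{t-u})\ge\vol(\ov V_t)-3u\,\ov V{}_t^2\cdot\ov\theta_1 .
$$
At $t=t_0$ the volume is $\ov V{}_{t_0}^3$. Going down to $t=0$ in steps of length $u\to0$ gives (\ref{volume}).

\medskip

{\bf Step 3: an upper bound.} Let $m$ be large and divisible. We count the sections of $m(\ov V+A)$ of norm at most $1$ at every place, logarithms of cardinalities being divided by the degree of the base field. Order by increasing weight the pairs $(i,k)$ with $i/t_1+k/t_2<m$.

Suppose that the Taylor coefficients of a section which precede $(i,k)$ vanish. The next one is then a well-defined element of the fibre of $mV$, twisted by the $i$-th and $k$-th powers of the two cotangent lines. Its norms are bounded by Cauchy's inequality. Apply this to differences of small sections. Once the previous coefficients are fixed, the logarithm of the number of possibilities for the next one is at most
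$$
m\big(A+h_{\ov V}(P,Q)+\epsilon\big)+i\kappa(P)+k\kappa(Q)+O(1),
$$
provided $A$ is large enough for this to be positive.

When all these coefficients are fixed, the section is known up to an element of $H^0(m\widetilde V)$. By Step~1 this space has dimension $\sim m^2\widetilde V^2/2$. Above any pair of roots of unity in $\PPP^1\times\PPP^1$, the values of $\langle Tx,y\rangle+\lambda\langle x,P\rangle$ add up to zero. So the points with $h_{\ov V}\le o(1)$ are Zariski dense. By the product formula, a non-zero integral section has archimedean norm at least $e^{-m(A+o(1))}$. By packing, each dimension of $H^0(m\widetilde V)$ contributes at most $m(A+o(1))$ to the count. Altogether,
$$
\frac16\vol(\ov V+A)\le\frac{t_1t_2}2\big(A+h_{\ov V}(P,Q)+\epsilon\big)+\frac{t_1t_2}6\big(t_1\kappa(P)+t_2\kappa(Q)\big)+\frac{\widetilde V^2}2A+o(1).
$$
Since $V^2=\widetilde V^2+t_1t_2$, the terms in $A$ cancel against those of (\ref{volume}).
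\end{proof}

\section{Rational points for Cartan structures}
\label{points}

\subsection{$\Xns(\p)$ and $\Xs(\p)$}

\begin{theo}
\label{main}
There are absolute constants $c$ and $q_0$ with the following property. Let $\p$ be a prime of $F$ of norm $q\ge q_0$, and let $X$ be $\Xns(\p)$ or $\Xs(\p)$. Then every $P\in X(K)$ satisfies $h(j(P))\le q^c$.
\end{theo}

\begin{rema}
{\rm The exponent $c$ could be computed from the proof. We do not claim that $q_0$ is effective, since the lower bound for $L(1,\Ad f)$ uses Siegel's theorem when $f$ has CM.}
\end{rema}

\begin{proof}
Let $g=(\frac12+o(1))n$ be the genus of $X$, and put $R=|P|$. By Lemma~\ref{quasi} and the last assertion of Theorem~\ref{heegner},
$$
|P_f|^2=e_f\,\frac{h(P)}d+O\big(q^c(1+R)\big)
$$
for all $f$, and $\sum_fe_f=2g$. So it is enough to bound $R$. Assume that $R$ exceeds a sufficiently large fixed power of $q$. Each $f\in\mathcal F$ is regular and occurs in $\mathrm{Jac}\,Y$, hence occurs exactly once in $\mathrm{Jac}\,Y$ and in $\mathrm{Jac}\,X$. Thus $e_f=2$, and
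\begin{equation}
\label{spread}
\frac{h(P)}d=(1+o(1))\frac{R^2}{2g},\qquad|P_f|^2=(1+o(1))\frac{R^2}g\quad(f\in\mathcal F).
\end{equation}

We now use the rationality of $P$. For $f\in\mathcal F$, the Heegner point $Q$ has infinite order in the abelian variety $A_f$ attached to $f$, which has no CM. By the theorem of Kolyvagin and Logachev, in the generality proved by Nekov\'a\v r \cite{Nek}, $A_f(K)\otimes\Q$ has dimension $1$ over the Hecke field. So $P_f$ and $Q_f$ are non-zero vectors on the same real line. There is therefore an element $T$ of $\mathrm{Hom}(\mathrm{Jac}\,X,\mathrm{Jac}\,Y)\otimes\R$, supported on $\mathcal F$, with
$$
TP=R\sum_{f\in\mathcal F}Q_f .
$$
On the $f$-component it is a similarity of ratio $r_f=R|Q_f|/|P_f|$.

Choose discs at $P$ and $Q$ as in Lemma~\ref{green}(a), with $|j|<1$ on those at $Q$. Put $\ell=|Q|^2$, which tends to infinity. By (\ref{spread}) and Theorem~\ref{heegner}(ii),
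$$
\tau=\sum r_f^2=(1+o(1))\,g\ell,\qquad\langle TP,Q\rangle=(1+o(1))\,\ell R .
$$
We apply Theorem~\ref{vojta} with
$$
a_2=\frac{3R}2,\qquad a_1=\frac{\tau+\ell}{a_2},\qquad\lambda=\frac\ell{3R},\qquad t_1=\frac\ell R,\qquad t_2=R .
$$
Its hypotheses hold, because $t_1t_2=\ell$, $\tau>\ell$ and $a_1\le q^c/R$.

\medskip

{\bf The right side.} As $h(Q)=0$,
$$
h_{\ov V}(P,Q)=a_1\frac{h(P)}d-\langle TP,Q\rangle-\lambda R^2=\Big(\frac13-1-\frac13+o(1)\Big)\ell R .
$$
By Lemma~\ref{green}(a), both $t_1\kappa(P)$ and $t_2\kappa(Q)$ are at most $(1+o(1))\ell R$.

At a finite place, each disc maps into a residue class of $\PPP^1$ and into a residue class of the N\'eron model of the Jacobian. All our metrics are trivial there, so $\epsilon_v=0$. At an archimedean place, $\ov\xi_2$ and $\ov P$ are flat on the bidisc, and $a_1\ov\xi_1$ contributes $O(a_1)$. The lifts of the Abel--Jacobi maps vary by $O(q^c)$ on the discs, by the bound for the Bergman measure, and $\tau\le q^c$. So $\ov{\mathcal P}$ contributes $O(q^c)$. Hence $\epsilon=o(R)$, and the right side of Theorem~\ref{vojta} is at most
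$$
-(1+o(1))\,\ell^2R .
$$

{\bf The left side.} We have $\ov\xi{}^2=0$ on each factor, and the flat bundles involved have product zero with $\ov\xi$. By the Faltings--Hriljac formula, the self-intersection of $\ov{\mathcal P}+\lambda\ov P$ on $X\times\{y\}$ is $-|T^*y+\lambda P|^2$, and that of $\ov{\mathcal P}$ on $\{x\}\times Y$ is $-|Tx|^2$. Therefore
$$
\ov V{}^3=-3a_2\Big(\sum_fr_f^2\,a_f(Y)+\lambda^2R^2\Big)-3a_1\sum_fr_f^2\,a_f(X)-\ov{\mathcal P}{}^3+3\lambda\sum_fr_f^2\;\ov L_f\cdot\ov P,
$$
the last products being taken on $X$. They equal $\pm\langle\Pi_f,P\rangle$, so the second and fourth terms are $O(q^c)$. So is the third. Indeed $\ov\theta_1+\ov\theta_2\pm2\tau^{-1/2}\ov{\mathcal P}$ are nef, which gives $|\ov{\mathcal P}{}^3|\ll\tau^{3/2}(\ov\theta_1+\ov\theta_2)^3$, and on each curve $\ov\theta{}^2\le2(\deg\theta)\sum_fa_f$, as in Lemma~\ref{quasi}.

By Theorem~\ref{heegner}(iii), $\sum_fr_f^2a_f(Y)\le(2.2+o(1))\,bg\ell=(1.1+o(1))\,nb\,\ell$. Hence
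$$
\ov V{}^3\ge-\frac92\Big((1.1+o(1))\,nb\,\ell+\frac{\ell^2}9\Big)R-o(R).
$$

Comparing the two sides yields $\ell\le(9.9+o(1))\,nb$. For $q$ large this contradicts $\ell\ge(11-o(1))\,nb$, which is Theorem~\ref{heegner}(i).
\end{proof}

\subsection{Composite levels}

A non-CM point $x$ of $X(1)(K)$ defines, through its fibre in the tower of congruence covers, a representation $\rho_x\colon\mathrm{Gal}(\ov\Q/K)\to\PGL_2(\widehat O_F)$.

\begin{coro}
\label{uniform}
There is an absolute constant $r_0$ such that, for every non-CM point $x$ of $X(1)(K)$, at most $r_0$ primes $\p$ have the property that $\rho_x$ mod $\p$ takes values in the normalizer of a Cartan subgroup. For all $\p$ of large norm, the $K$-points of $\Xns(\p^{r_0})$ and $\Xs(\p^{r_0})$ are CM points.
\end{coro}

\begin{proof}
We may discard the finitely many primes of norm less than $q_0$, and enlarge $q_0$ at will. Let $\mathfrak n$ be a product of $r$ of the remaining primes, repetitions being allowed. Assume that, modulo each prime power dividing $\mathfrak n$, the image of $\rho_x$ lies in the normalizer of a Cartan subgroup. We must bound $r$. Let $q$ be the least norm of a prime factor of $\mathfrak n$. Then $h(x)\le q^c$ by Theorem~\ref{main}.

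There is a unitary Shimura curve of PEL type whose adjoint datum is that of $X(1)$ (\cite{Car}, Section~2). Fix a neat level for it. The point $x$ lifts to that curve over a field of bounded degree. This gives an abelian variety $A$ of fixed dimension, with Faltings height $O(1+h(x))$. Its rational homology is $B\otimes_FK'$ for a fixed CM field $K'$. Galois acts on its Tate modules by right multiplications, which agree with $\rho_x$ up to the centre. Since $x$ is not CM, all endomorphisms of $A$ commute with right multiplication by $B$.

Over an extension $k$ of degree $O(2^r)$, the Galois action commutes modulo $\mathfrak n$ with right multiplication by an element $\beta$ of the maximal order which is non-scalar modulo each prime factor of $\mathfrak n$. By Masser and W\"ustholz \cite{MW}, there is a positive integer $m\ll\max([k:\Q],h_{\mathrm{Fal}}(A))^c$ such that, for every integer $m'$, the product by $m$ of any Galois endomorphism of $A[m']$ comes from an endomorphism of $A$. Take $m'\in\mathfrak n$, and apply this to the product of $\beta$ with a generator of $m'\mathfrak n^{-1}$. It follows that $m\beta$ is scalar modulo $\mathfrak n$, so $\mathfrak n$ divides $m$. Therefore
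$$
q^r\le\Nm\mathfrak n\le m^5\ll(2^rq)^c .
$$
If $q_0\ge4^c$, this bounds $r$.
\end{proof}

\end{document}
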